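\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\tB}{\tilde B}
\newcommand{\tK}{\tilde K}
\newcommand{\tX}{\tilde X}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\git}{/\!\!/}
\newcommand{\red}{/\!\!/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\title{Finiteness and Strong Rigidity for Quaternionic-K\"ahler Orbifolds
with Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
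\maketitle

\begin{abstract}
We study compact quaternionic-K\"ahler orbifolds of dimension $4n\ge 8$ and
positive scalar curvature, with no restriction on their volume or
singularities. Only finitely many in each dimension are simply connected and
have $b_2=0$. For $n\ge5$, every simply connected one reduces by a torus to a
member of a finite list, and those with large $b_2$ are abelian reductions of
quaternionic projective spaces.
\end{abstract}

A Riemannian metric in dimension $4n\geq 8$ is {\em quaternionic-K\"ahler} if
its holonomy lies in $Sp(n)\cdot Sp(1)$. Such a metric is Einstein. We call it
{\em positive} if the underlying space is compact and connected and the scalar
curvature is positive. LeBrun \cite{L} proved two theorems about positive
quaternionic-K\"ahler manifolds: there are finitely many in each dimension, up
to homothety, and $Gr_2(\C^{n+2})$ is the only one with $b_2\neq0$. The
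conjecture \cite{LS} that all of them are symmetric has now been proved in the
preprints \cite{O,HLW}; see also \cite{F}.

As LeBrun observed, both of his theorems are false for orbifolds. One can
divide by finite groups. One can also reduce $\HP_k$ by a torus, following
Galicki and Lawson \cite{GL}, and this gives examples with arbitrarily large
$b_2$ in every dimension \cite{BG}. The finiteness and boundedness theorems
available for orbifolds therefore assume a bound on the degrees of generators
\cite{N} or on the volume \cite{XZ}. We shall show that, once these two
constructions are taken into account, no such bound is needed.

By Myers' theorem, a positive quaternionic-K\"ahler orbifold has a finite cover
$M$ which is simply connected in the orbifold sense. Over $M$ lies a
hyper-K\"ahler cone $X$, which is an affine symplectic variety. A torus of
isometries, with complexification $T$ and moment map $\mu$, has a {\em
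reduction} $X\red T=\mu^{-1}(0)\git T$. This is the cone over the
Galicki--Lawson quotient of $M$. The {\em symmetry rank} of $M$ is the rank of
its isometry group.

\begin{main}[Finiteness Theorem]\label{A}
Fix $n\ge2$, and let $M$ range over the simply connected positive
quaternionic-K\"ahler $4n$-orbifolds.
\begin{description}
\item[(a)] There is a finite set of conical symplectic varieties such that
every $M$ of symmetry rank less than $n$ has a reduction $X\red T$ in this set,
for some possibly trivial torus $T$. If $n\ge5$, this holds for every $M$.
\item[(b)] Up to homothety, only finitely many $M$ have $b_2(M)=0$, and only
finitely many have finite isometry group.
\end{description}
\end{main}

The Grassmannian $Gr_2(\C^{n+2})$ is the reduction of $\HP_{n+1}$ by a circle,
so the next result is the orbifold counterpart of LeBrun's second theorem.

\begin{main}[Strong Rigidity]\label{B}
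For each $n\ge2$ there is a constant $c_n$ with the following property. Let $M$
be a simply connected positive quaternionic-K\"ahler $4n$-orbifold with
$b_2(M)>c_n$. Then $M$ has symmetry rank at least $n$. If $n\ge5$, then $M$ is
homothetic to the Galicki--Lawson quotient of some $\HP_k$ by a compact abelian
group.
\end{main}

Using Birkar's theorems \cite{B1,B2}, we show that an infinite sequence of
cones must collapse along isotropic complex tori, over bases which form a
bounded family. The tori may have monodromy. Our main task is to prove that
quotient singularities leave almost no room for it. The classification of
smooth examples is not used.

Several ideas come from the theory of Coulomb branches. The variety $Y$ of \S3
imitates abelianization \cite{BDG,BFN}, the function $p$ in Lemma \ref{flat} is
the exponent in the monopole formula \cite{CHZ}, and the local models in \S4
are the Atiyah--Hitchin and $D_2$ surfaces, as in \cite{SW}. Torus actions are
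described by divisors in the manner of \cite{AH}. Part (b) of Theorem \ref{A}
is analogous to the $\pi_2$-finiteness theorem \cite{PT}, which requires a
curvature bound.

\section{Preliminaries}

Let $M$ be a simply connected positive quaternionic-K\"ahler $4n$-orbifold,
$n\geq2$, and put $m=n+1$. Its Konishi bundle is a 3-Sasakian orbifold whose
fundamental group has order at most $2$. Let $X$ be the Riemannian cone over
the universal cover of this bundle. We use the following standard consequences
of the twistor construction \cite{S,Sw,BG}.
\begin{itemize}
\item $X=\Spec R$, where $R=\bigoplus_{k\ge0}R_k$ is normal of dimension $2m$.
The twistor space $Z=\Proj R$ is a K\"ahler--Einstein Fano orbifold, with no
isotropy in codimension one.
\item $X-0$ is a complex orbifold with a symplectic form $\omega=d\theta$ of
degree $2$, where $2\theta$ is the contraction of $\omega$ with the Euler
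field. The form $\omega$ extends to resolutions of $X$.
\item $X_{reg}$ is simply connected, $\Cl(X)\cong\Z^{b_2(M)}$, and the Poisson
bracket makes $R_2$ the complexified Lie algebra of Killing fields of $M$.
\end{itemize}
Over a chart of $M$, the orbifold $X-0$ is the quotient of a $(\C^2-0)$-bundle
by a finite group $\Gamma\subset Sp(n)\times Sp(1)$. A twistor line has normal
bundle $\cO(1)^{2n}$. Hence the leading Taylor term of $0\neq f\in R_k$ along a
fiber is a homogeneous polynomial of degree $k$ in fiber coordinates $x_0,x_1$
and normal coordinates $y_1,\dots,y_{2n}$. In particular, $f$ has multiplicity
at most $k$ at each point of a chart.

A {\em valuation} will mean $w=c\ord_E$, with $c\in\Q_{>0}$ and $E$ a prime
divisor on some birational model. Its log discrepancy with respect to a
rational top-degree form $\Omega$ is $A(w)=c(1+\ord_E\Omega)$. This number is
unchanged by finite field extensions. On $X$ we take $\Omega=\omega^m$.

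We use two results of \cite{BCHM}. Any finite set of exceptional divisors of
log discrepancy at most $1$ over a klt variety can be extracted by a birational
morphism. On a variety of Fano type over an affine base, the section ring of a
finitely generated semigroup of $\Q$-divisors is finitely generated.

\begin{defn}
A {\em cone of index $2m$} is a positively graded klt affine variety whose
canonical sheaf is generated by a form of degree $2m$. For a homogeneous
valuation $w$, let $\alpha(w)$ be the maximum of $-w(f)/\deg f$ over
homogeneous non-constant regular functions $f$. We call $w$ {\em
$\epsilon$-short} if it is integer-valued, $A(w)=0$, and $\alpha(w)<\epsilon$.
\end{defn}

\begin{lem}\label{bab}
The cones of index $2m$ and dimension at most $2m$ which have no
$\epsilon$-short valuation form a bounded family of graded varieties.
\end{lem}
\begin{proof}
Let $(P,\Delta)$ be the quotient of the punctured cone by $\C^*$, with its
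orbifold boundary. It is a klt log Fano pair. For a divisor $E$ over $P$, of log
discrepancy $a$, extend $\ord_E$ to the homogeneous valuation $v$ centered on
the punctured cone. Then $A(v)=a$. Write the canonical form as
$\varphi\,\Omega_P\wedge dh/h$, with $\Omega_P$ a rational form on $P$, $h$
homogeneous, and $\deg\varphi=2m$. This shows that $v(\varphi)\equiv a\bmod\Z$.
If $f$ has degree $k$, then $f^{2m}/\varphi^k$ is a function on $P$, so
$2m\,v(f)\equiv ka \bmod\Z$. Thus $w=2m\,v-a\deg$ is integer-valued, with
$A(w)=0$ and $\alpha(w)=a$. Hence $a\ge\epsilon$.

The coefficients of $\Delta$ therefore lie in a finite set, and $\epsilon$-lc
log Fano varieties of given dimension are bounded \cite[Theorem 1.1]{B2}. So
$-p(K_P+\Delta)$ is very ample and of bounded degree for some bounded $p$. The
coordinate ring then has a system of parameters of degree $2mp$. It is
Cohen--Macaulay, with canonical module generated in positive degree, so it is
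free of bounded rank over these parameters, with generators of degree less than
$4m^2p$.
\end{proof}

\begin{prop}\label{fin}
The graded variety $X$ determines $M$ up to homothety. For given $n$ and
$\epsilon$, only finitely many $M$ have a cone with no $\epsilon$-short
valuation.
\end{prop}
\begin{proof}
The K\"ahler--Einstein metric of $Z$ is unique up to automorphisms
\cite{BBEGZ}, so $X$ determines the cone metric. Suppose that its holonomy is
reducible. The component of the Euler field along a proper parallel subbundle
generates a flow which contracts that factor homothetically, while keeping a
general point in a compact part of $X-0$. Since curvature is bounded there,
each factor is flat. Then $X=\C^{2m}$ and $M=\HP_n$. Otherwise the holonomy is
$Sp(m)$ by Berger's theorem, so the metric determines the three K\"ahler forms
up to rotation, and hence $M$.

Namikawa \cite{N} proved that there are finitely many conical symplectic
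varieties of given dimension whose rings are generated in bounded degree. With
Lemma \ref{bab}, this gives the second assertion.
\end{proof}

\begin{lem}\label{short}
Let $\epsilon\le1/2m$. Then $X$ has finitely many $\epsilon$-short valuations.
Each of them satisfies $w(\{f,g\})\ge w(f)+w(g)$, and has an $\epsilon$-short
partner $\bar w$ with $w+\bar w\le0$ on $R-0$.
\end{lem}
\begin{proof}
Put $\alpha=\alpha(w)$. The valuation $v=w+\alpha\deg$ is centered on $X-0$,
and $A(v)=2m\alpha<1$. It is determined by its restriction to $Z$, which is an
integer multiple of a divisor of log discrepancy less than $1$. This gives
finiteness.

Extend $v$ and $w$ to a chart at a point of the center. Since $w$ is
integer-valued on $\Gamma$-invariant functions, some element $\gamma$ of the
inertia group multiplies the leading term of every function $g$ by
$e^{2\pi i\,w(g)}$. It fixes the corresponding point of the twistor space.
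Choose $x_0,x_1,y_j$ to be $\gamma$-eigenfunctions of degree one, with only
$x_0$ non-zero at this point. Since $\gamma\in Sp(n)\times Sp(1)$, we can index
them so that the $m$ non-negative numbers
$$v(x_1/x_0),\qquad v(y_j/x_0)+v(y_{n+j}/x_0)\quad(1\le j\le n)$$
are all congruent to $2\alpha$ modulo $\Z$. Their sum is at most
$A(v)=2m\alpha$, with equality only if $v$ is monomial in these coordinates. So
each equals $2\alpha$, and $w$ is monomial, with
$$w(x_0)=-\alpha,\quad w(x_1)=\alpha,\quad
w(y_j)=-w(y_{n+j})\in[-\alpha,\alpha].$$

Write $\theta$ in terms of the logarithmic differentials of the coordinates.
Each monomial has integer weight, by $\gamma$-invariance, and this weight is at
least $-2\alpha>-1$. So the coefficients of $\theta$ and $\omega$ have
$w\geq0$. The Pfaffian of $\omega$ has $w=A(w)=0$. The coefficients of the
inverse of $\omega$ therefore have $w\ge0$, which is the bracket inequality.

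Let $\bar w$ be the monomial valuation with the opposite weights, in
$\gamma$-eigencoordinates at the antipodal point of the twistor line. It is
$\epsilon$-short. If a monomial of weight $c$ occurs in the leading term of $f$
along the fiber, then $w(f)\le c$ and $\bar w(f)\le-c$.
\end{proof}

\begin{lem}\label{compl}
For each $d\geq1$ there is an integer $p=p(n,d)$ such that every non-zero
homogeneous $z\in R$ of degree at most $d$ divides some
$0\neq\varphi\in R_{2mp}$ with $A(w)\ge w(\varphi)/p$ for all valuations $w$ of
$\C(X)$.
\end{lem}
\begin{proof}
By the multiplicity bound, $(Z,\frac1{2d}\dv z)$ is a klt log Fano pair, and
its coefficients lie in a finite set. Boundedness of complements
\cite[Theorem 1.7]{B1} gives a bounded $p$, which we may take divisible by
$2d$, and a log canonical pair $(Z,\Theta)$ with $\Theta\ge\frac1{2d}\dv z$ and
$p(K_Z+\Theta)\sim0$. Let $p\Theta=\dv\varphi$. Since $X$ is birational to
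$Z\times\C^*$, the pluri-form $(\omega^m)^{\otimes p}/\varphi$ has at most
logarithmic poles on every model.
\end{proof}

\section{Torus Fibrations}

We now fix a sequence $M_i$ of pairwise non-homothetic simply connected
positive quaternionic-K\"ahler $4n$-orbifolds. We pass to subsequences freely,
take $i$ large, and omit it from the notation. ``Bounded'' means bounded
independently of $i$, and $C$ denotes such a bound.

By Proposition \ref{fin}, $X$ has $\epsilon$-short valuations for some
$\epsilon=\epsilon_i\to0$. We call them {\em short}, and set
$$R^{(j)}=\{f\in R: w(f)\ge-j\text{ for all short }w\},\qquad S=R^{(0)}.$$
Extracting the corresponding divisors over $Z$ gives a variety of Fano type.
Hence $S$ is finitely generated, and each $R^{(j)}$ is a finite $S$-module. By
Lemma \ref{short}, $\{S,R^{(j)}\}\subset R^{(j)}$, and short valuations are
trivial on the fraction field $K$ of $S$. The ring $S$ is integrally closed in
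$\C(X)$, so $K$ is algebraically closed in $\C(X)$. Since short valuations are
integer-valued,
\begin{equation}\label{low}
R_k\subset S\quad\text{for }k<1/\epsilon .
\end{equation}
Put $B=\Spec S$ and $r=2m-\dim B\ge1$. {\em We choose the subsequence and the
numbers $\epsilon_i\to0$ so that $r$ is constant and as large as possible.}

\begin{prop}
The geometric generic fiber $F$ of $X\to B$ is an isotropic algebraic torus. In
particular, $r\le m$.
\end{prop}
\begin{proof}
Divide $\omega^m$ by a top form on $B$ to get a volume form $\Omega_F$ on
$F_{reg}$. The function $\varphi$ of Lemma \ref{compl} lies in $S$ by
(\ref{low}), so $\Omega_F$ is a logarithmic form.

Let $\pi$ be the Poisson tensor, and let $\beta_1,\dots,\beta_l$ be a basis of
its kernel on $\Omega^1_K$. The vector fields $\pi(\beta_j)$ on $X$ commute,
are tangent to $F$, and frame the kernel of $\omega|_F$. They preserve the
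finite-dimensional spaces $R^{(j)}\otimes_S K$. So they lie in the Lie algebra
of a connected commutative linear algebraic group $G$ acting faithfully on $F$.
They are tangent to the boundary of an equivariant normal crossing
compactification of $F_{reg}$. Contracting $\Omega_F$ with all of them
therefore gives a logarithmic form, which is a non-zero constant multiple of
$(d\theta|_F)^{(r-l)/2}$. A non-zero logarithmic form is never exact \cite{D}.
Hence $l=r$, the fiber is isotropic, and $G$ has an open orbit.

This orbit carries a logarithmic volume form, so $G$ is a torus and $\Omega_F$
is its invariant form. Thus $F$ is a normal affine toric variety. It has no
boundary divisor, since $\Omega_F$ would have a pole there.
\end{proof}

Let $\tK/K$ be the splitting field of this torus, $W$ its Galois group, and $N$
the cocharacter lattice. By Hilbert's Theorem 90,
$$R\otimes_S\tK=\bigoplus_{\chi\in N^*}\tK\,t^\chi .$$
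We write $f=\sum f_\chi$ accordingly, and call the $\chi$ with $f_\chi\ne0$ the
{\em weights} of $f$. The torus $T=N\otimes\C^*$ acts on this ring. It commutes
with the grading and is normalized by $W$. As $GL_r(\Z)$ has finitely many
conjugacy classes of finite subgroups, we may assume that $W\subset GL(N)$ is
independent of $i$.

Let $\xi_\lambda$ be the vector field of $\lambda\in N$. It equals $\pi(\beta)$
for a form $\beta$ over $\tK$. Since $\theta(\pi(db))$ is a constant multiple of
$b$ for homogeneous $b$, the function $\mu_\lambda=\theta(\xi_\lambda)$ lies in
$\tK$. The Lie derivative of $\theta$ along $\xi_\lambda$ is thus
$T$-invariant, and therefore zero. So $T$ preserves $\theta$, and $\mu$ is a
moment map of degree $2$. It follows that $\tK=K(\mu)$.

Define a top form $\Omega$ over $\tK$ by
$\omega^m=\Omega\wedge\bigwedge dt_j/t_j$. The $T$-invariant extensions of a
valuation $u$ of $\tK$ are
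$$w\Big(\sum a_\chi t^\chi\Big)=\min\big(u(a_\chi)+\pr\chi\lambda\big),
\qquad\lambda\in N_\Q,$$
and they satisfy $A(w)=A(u)$. Hence, in the notation of Lemma \ref{compl},
\begin{equation}\label{lc}
A(u)\ge u(\varphi)/p .
\end{equation}

\begin{lem}
The functions $\mu_\lambda$ are integral over $S$.
\end{lem}
\begin{proof}
Let $\cO$ be the local ring of a prime divisor of $B$, and extend its valuation
to $\tK$. By (\ref{lc}), $\Omega$ has a pole of order at most one. So does
$d\mu_1\wedge\dots\wedge d\mu_r$, which is a constant times the contraction of
$\Omega$ with $\pi^{m-r}$. Let $\beta_j=\sum c_{jk}\,d\mu_k$ be a basis of the
kernel of $\pi$ in $\Omega^1_\cO$. Then $\det c$ vanishes to order at most one.
The derivations $\pi(\beta_j)$ preserve the finite $\cO$-modules
$R^{(l)}\otimes\cO$. Their eigenvalues are therefore integral over $\cO$, and
so are the $c_{jk}$. Thus each $d\mu_k$ has a pole of order at most one, and
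$\mu_k$ has no pole.
\end{proof}

\begin{lem}\label{wts}
There are linearly independent $\lambda_1,\dots,\lambda_r\in N$ such that
$|\pr\chi{\lambda_j}|\le C\epsilon k$ for every weight $\chi$ of every
$f\in R_k$.
\end{lem}
\begin{proof}
An extension of a short valuation to $R\otimes\tK$ is trivial on $\tK$ and has
$A=0$. It is therefore toric: $w(f)=\min\pr\chi\lambda$, over the weights of
$f$, for some $\lambda\in N$. The set of these $\lambda$ is $W$-invariant. It
spans $N_\Q$, for if $\chi$ annihilates it, then the symmetric functions of the
conjugates of $t^\chi$ lie in $K$, and $\chi=0$.

For such $\lambda$ we have $\pr\chi{g\lambda}\ge-\epsilon k$ for all $g\in W$.
So it suffices to bound $\pr\chi{\lambda_0}$ from above, where
$\lambda_0=\sum_g g\lambda\neq0$. Since $\mu_{\lambda_0}\in S$, the field
$\xi_{\lambda_0}$ preserves $R_k$. Its toric valuation is $|W|\epsilon$-short.
Applying Lemma \ref{short} to an eigenvector gives
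$\pr\chi{\lambda_0}\le|W|\epsilon k$.
\end{proof}

\section{Walls and Mirrors}

Let $\tB$ and $\tX$ be the normalizations of $B$ and $X$ after the extension
$\tK/K$. We have a morphism $\mu:\tB\to\mathfrak t^*$. Choose $\lambda$ with
trivial stabilizer in $W$, and let $z\in S$ be the discriminant of
$\mu_\lambda$. It has bounded degree. Away from $z=0$, the cover $\tX\to X$ is
\'etale, so the fields $\xi_\lambda$ are regular and $T$ acts on $\tX$. We call
a prime divisor of $\tX$ {\em vertical} if it does not dominate $\tB$.

For a reflection $s\in W$, let $\lambda_s\in N$ and $\chi_s\in N^*$ be
primitive $(-1)$-eigenvectors with positive pairing. Define $\ell_s(\chi)\ge0$
by $\chi-s\chi=\pm\ell_s(\chi)\chi_s$. Thus
$$\ell_s(\chi)=e_s|\pr\chi{\lambda_s}|,\qquad
e_s=2/\pr{\chi_s}{\lambda_s}\in\{1,2\}.$$

\begin{lem}\label{div}
For each vertical divisor $D\subset\tX$ there is a $T$-invariant valuation
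$w_D=\ord_E$, equal to $\ord_D$ on eigenvectors, such that $\omega$ is regular
and non-degenerate at the generic point of $E$. If $D$ is unramified over $X$,
then $E=D$. Otherwise its inertia group is generated by a reflection $s$, and
\begin{itemize}
\item $\mu_{\lambda_s}$ is a local equation for both $D$ and $E$;
\item $D$ is obtained by blowing up a divisor of $E$ fixed pointwise by $s$;
\item the torus $\ker\chi_s$ and the derivation
$\mu_{\lambda_s}\xi_{\lambda_s}$ preserve the local ring of $D$.
\end{itemize}
\end{lem}
\begin{proof}
In the unramified case the fields $\xi_\lambda$ are regular along $D$ and
tangent to it, so $\ord_D$ is $T$-invariant.

Otherwise let $s$ generate the inertia group. Near a general point of the image
of $D$ in $X$, take Darboux coordinates in which the equation $h$ of this
divisor is a root of an element of $S$. Let $y$ be conjugate to $h$. The
$\mu_\lambda$ commute with $h$, so they are Puiseux series in $h$ independent
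of $y$. For $\lambda\in(1-s)N$ they vanish on $D$. The functions
$x_\chi=t^\chi/s(t^\chi)$ restrict to non-zero constants on $D$. Hence, as
$h\to0$,
$$\pr{\chi-s\chi}{\lambda}=\xi_\lambda\log x_\chi
=\pm\,\partial_h\mu_\lambda\cdot\partial_y\log x_\chi+o(1).$$
A limit of matrices of rank one has rank at most one, so $s$ is a reflection.
Put $\lambda=\lambda_s$. Then $\mu_\lambda$ is odd in $\sqrt h$, and the same
identity shows that it vanishes to first order in $\sqrt h$. Thus
$\mu_\lambda\xi_\lambda$ is regular, non-zero and tangent to $D$. For $s\nu=\nu$
the field $\xi_\nu$ is regular and tangent to $D$, because $\mu_\nu$ is
holomorphic in $h$.

Take a model $Q$ of the field of $\lambda$-invariants on which $D$ dominates a
divisor. The map to $Q$ is smooth at the generic point of $D$, with fibers
tangent to $\mu_\lambda\xi_\lambda$. Let $t$ be an eigenvector of
$\lambda$-weight one which is a unit at $D$. The birational map to
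$Q\times\C^*$ given by $t$ has Jacobian vanishing to first order on $D$. So $D$
is obtained by blowing up a divisor of $E=\{\mu_\lambda=0\}$, which $s$ fixes
because it fixes $D$. The form $\theta-\mu_\lambda\,dt/t$ comes from a regular
form on $Q$. Finally, $\omega^m$ vanishes to first order on $D$, so it does not
vanish on $E$.
\end{proof}

A symplectic automorphism of finite order cannot fix a hypersurface, so $T$
acts generically freely on $E$. Hence $w_D$ restricts to a valuation $u_D$ of
$\tK$ with value group $\Z$ and $A(u_D)=1$. Every prime divisor of $\tB$ occurs
among the $u_D$, since these valuations define $\C[\tB]$. Therefore $\Omega$
generates the canonical sheaf of $\tB$, and $\mu$ is a submersion in
codimension one.

Moreover, $\tB$ is klt. For valuations with $u(z)>0$ this follows from
(\ref{lc}), with $z\mid\varphi$. Away from $z=0$, the variety $\tB$ is a torus
quotient of $\tX$, so it has rational Gorenstein singularities \cite{Bo}. Thus
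$\tB$ is a cone of index $2m$.

Let $\C[Y]\subset\C[\tX]$ be the subring spanned by $T$-eigenvectors. Its part
of weight $\chi$ is the space of sections of
$$\mathcal D(\chi)=\sum_u\ \min_{u_D=u}w_D(t^\chi)\cdot[u]$$
on the model of $\tB$ which extracts the exceptional $u_D$. As $\mathcal D$ is
piecewise linear, $\C[Y]$ is finitely generated. Both $T$ and $W$ act on the
normal variety $Y$, we have $Y\git T=\tB$, and $Y=\tX$ away from $z=0$. The
vertical divisors of $Y$ are among the $w_D$, so $\omega$ is symplectic on
$Y_{reg}$. Invariant valuations centered on $Y$ have $A(w)=A(u)>0$, so $Y$ has
canonical singularities. By \cite{N2}, $\omega$ extends to its resolutions.

We recall two results of Kaledin \cite[Theorem 2.3, Lemma 2.9]{K}. Such a
variety has finitely many symplectic leaves. On any subvariety of a resolution,
$\omega$ is generically pulled back from the image of that subvariety. Since
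the Euler field is tangent to the leaves,
\begin{equation}\label{fix}
\mu_\nu(x)=0\quad\text{whenever $\nu\in N$ fixes }x\in Y.
\end{equation}

\begin{lem}\label{base}
Every $u_D$ is a divisor of $\tB$. The map $\mu:\tB\to\mathfrak t^*$ is flat,
and is smooth outside a set which has codimension at least two in each fiber.
The inverse image of any linear subspace is normal and irreducible.
\end{lem}
\begin{proof}
Take an equivariant resolution of $Y$ containing $E$. Some one-parameter
subgroup, possibly trivial, carries the image of a general point of $E$ to a
limit with closed orbit. These limits sweep out a subvariety $\Phi\subset Y$.
By invariance and Kaledin's lemma, $\omega|_E$ is pulled back from $\Phi$, so
$\dim\Phi\ge2m-2$. Let $d$ be the dimension of the general stabilizer on
$\Phi$. Since $\mu(E)$ has codimension at most one, (\ref{fix}) gives $d\le1$.
The image of $E$ in $\tB$ has dimension $\dim\Phi-r+d$. It is thus a divisor,
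unless $d=0$ and $\dim\Phi=2m-2$. In that case $\Phi$ is generically symplectic
with a locally free action, so $\mu(\Phi)$ is dense and $z$ does not vanish on
$\Phi$. Then $D$ is a divisor of $Y$ whose general orbits are closed, and
$\Phi=D$, a contradiction.

Next we argue as in \cite{SL}. Divide each leaf of $Y$ into the loci with a
given stabilizer $H$. These are symplectic manifolds on which $T/H$ acts freely,
and the points with closed orbit in $Y$ form open subsets of them. At such a
point, the differentials of invariant functions span the conormal space of the
orbit. Their Hamiltonian fields therefore span the tangent space of the level
set of $\mu$. It follows that each fiber of $\mu$ in $\tB$ is a finite union of
symplectic leaves. These have even dimension at most $2m-2r$. As $\tB$ is
Cohen--Macaulay, $\mu$ is flat.

Near a leaf of dimension $2m-2r$, Hamiltonian flows split $\tB$ as the product
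of the leaf and a normal germ. This germ is finite over $\mathfrak t^*$ and
\'etale in codimension one, hence \'etale. So $\mu$ is smooth there. The
inverse image of a linear subspace is now normal by Serre's criterion, and is
connected because it is a cone.
\end{proof}

Suppose that two of the valuations $w_D$ over a divisor $\Delta\subset\tB$
differ by $0\ne\nu\in N$. An eigenvector which does not vanish on the closed
orbit over a general point of $\Delta$ is a unit near that fiber, so its weight
annihilates $\nu$. Hence $\nu$ fixes the orbit, and $\Delta=\dv\mu_\nu$ by
(\ref{fix}). The $w_D$ over $\Delta$ thus lie on a line.

\begin{defn}
A divisor of $\tB$ with more than one $w_D$ over it is a {\em wall}. Its {\em
wall vector} $\nu$, defined up to sign, is the difference of the two extreme
valuations. A divisor of $\tB$ under a ramified $D$ is a {\em mirror}, and its
{\em coroot} is $\lambda_s$.
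\end{defn}

Sums over $\nu$ will have one term for each wall. A mirror is never a wall.
Otherwise $s$ would exchange the extreme valuations, so these would be
unramified. The components $f_\chi$ of any $f\in\C[\tX]$ would be regular along
them, hence along every divisor over $\Delta$, and $\ord_D$ would be
$T$-invariant. So the extreme valuations over a wall are unramified divisors
$D_\nu^\pm$ of $\tX$. Over smooth points which lie on no wall, $Y\to\tB$ is a
principal $T$-bundle.

Since $X_{reg}$ is simply connected, the reflections in mirrors generate $W$.
Let $D$ be a ramified divisor with reflection $s$. By Lemma \ref{div}, for
$f\in R$, $\chi\in N^*$ and any polynomial $P$,
\begin{equation}\label{string}
\ord_D\sum_{\chi'\in\chi+\Z\chi_s}P(\pr{\chi'}{\lambda_s})\,f_{\chi'}\ \ge\ -\deg P .
\end{equation}

\begin{prop}\label{bdd}
The cones $\tB$ form a bounded family.
\end{prop}
\begin{proof}
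If not, Lemma \ref{bab} gives a $\delta$-short valuation $u$ on $\tB$, with
$\delta=\delta_i\to0$. It is non-negative on functions of bounded degree, such
as $z$ and $\varphi/z$. So (\ref{lc}) gives $u(z)=0$.

We have $u+\delta\deg\ge0$ on the invariants of $\C[Y]$. By Farkas' lemma,
applied to generators of $\C[Y]$, some real $T$-invariant extension $w'$ of $u$
has $w'+\delta\deg\ge0$ on $\C[Y]$. Translate $w'$ by $\sum c_j\lambda_j$, with
$0\le c_j<1$ and $\lambda_j$ as in Lemma \ref{wts}, to get an integer-valued
extension $w$.

Let $f\in R_k$. By Lemma \ref{wts}, a coset of $\Z\chi_s$ contains at most
$1+C\epsilon k$ weights of $f$. Taking $P$ in (\ref{string}) to vanish at all
but one of them, we find that $z^jf_\chi\in\C[Y]$ for some $j\le C\epsilon k$.
Hence $w(f)\ge-C(\delta+\epsilon)k$. Also $A(w)=0$. So $w$ becomes short when
$\epsilon_i$ is replaced by a larger sequence tending to zero. As $w$ is
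non-trivial on $K$, this makes $K$ smaller and increases $r$, contrary to our
choice.
\end{proof}

We may now regard the $(\tB,W,\mu)$ as fibers of one family over an irreducible
base, at points which eventually leave every proper closed subset. The
varieties $\Proj\C[\tB]$ are of Fano type, so their resolutions have
$h^1(\cO)=h^2(\cO)=0$. After shrinking the base and taking a finite cover,
$\Cl(\tB)$ is therefore a fixed finitely generated group, generated by divisors
defined in the family. Since walls are principal divisors, the class
$c(\chi)\in\Cl(\tB)$ of $\mathcal D(\chi)$ is additive and $W$-equivariant in
$\chi$.

\begin{lem}\label{class}
For no sequence of characters $\chi\ne0$ are $c(\chi)$ and
$\sum_\nu|\pr\chi\nu|$ both bounded.
\end{lem}
\begin{proof}
Otherwise $\pm c(\chi)$ contain effective homogeneous divisors $G_\pm$ of
bounded degree. They correspond to $g_\pm\in\C[Y]$ of weights $\pm\chi$, with
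$$\dv(g_+g_-)=G_++G_-+\sum_\nu|\pr\chi\nu|\dv\mu_\nu .$$
So $g_+$ has bounded degree. By (\ref{low}), the symmetric functions of its
conjugates lie in $S$. Then $g_+\in\tK$, and $\chi=0$.
\end{proof}

\section{Local Estimates}

We now bring in the fact that $X-0$ has quotient singularities. Fix a mirror,
with reflection $s$, and a ramified divisor $D$ over it. Write
$\lambda=\lambda_s$ and $e=e_s$. Let $B^\circ\subset\tB$ be the set of smooth
points where $d\mu_\lambda\ne0$ and which lie on no wall and no other mirror.
Over $B^\circ$, the center $\Xi\subset Y$ of $D$ is a component of the fixed
locus of $s$.

\begin{defn}
A {\em probe of order $a$} is a family of holomorphic maps $\iota_\rho$,
$\rho\to0^+$, from the closed unit disc to $Y|_{B^\circ}$, such that
$$\iota_\rho(-\zeta)=s\,\iota_\rho(\zeta),\qquad\iota_\rho(0)\in\Xi,\qquad
\mu_\lambda(\iota_\rho(\zeta))=c\rho^a\zeta\quad(c\ne0),$$
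and whose projections converge uniformly to a point $b\ne0$ of $\tB$. It has
{\em length} $H>0$ if each $f\in R$ is bounded, uniformly in $\rho$, on the
annuli
$$\{\lambda(t)\,\iota_\rho(\zeta):\ \rho^{eH}\le|t|\le\rho^{-eH}\},\qquad|\zeta|=1 .$$
\end{defn}

In such estimates the index $i$ is held fixed.

\begin{lem}\label{neck}
A probe of order $a$ and length $H$ satisfies $2H\le a$.
\end{lem}
\begin{proof}
Blow up $\Xi$ in $Y|_{B^\circ}$ and delete the strict transform of
$\{\mu_\lambda=0\}$. The resulting manifold $U$ maps to $\tX$, since all its
divisors are divisors of $\tX$. The involution $s$ fixes exactly the
exceptional divisor. So $U/s$ is smooth, and $U/s\to X$ is \'etale in
codimension one.

The discs lift to $U$, and their images in $X$ are bounded by the maximum
principle. Pass to a convergent subsequence, and let $x$ be the limit of their
centers. Then $x\ne0$, because $b\neq0$. The coefficient of $t^j$ in $f$ is
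$O(\rho^{eH|j|})$ on $|\zeta|=1$. Its pole at $\zeta=0$ has order independent
of $\rho$, so the same estimate holds on any fixed smaller circle. Let
$O=\tilde O/\Gamma$ be a small orbifold neighborhood of $x$. Choose $r_0$ small
and then $c_0$ large. For small $\rho$, the disc $|\zeta|\le r_0$ and the
annuli
$$|\zeta|=r_0,\qquad c_0\rho^{eH}\le|t|\le(c_0\rho^{eH})^{-1}$$
map into $O$. By purity, $\tilde O\to O$ pulls back to an \'etale cover of the
inverse image of $O$ in $U/s$.

The set $|\zeta|=r_0$, $|t|=1$, modulo $(\zeta,t)\sim(-\zeta,1/t)$, is a Klein
bottle. Let $\gamma$ and $\gamma'$ be the monodromies of the $t$-circle and of
the section $t=1$. They satisfy $\gamma'\gamma\gamma'^{-1}=\gamma^{-1}$. The
section bounds a disc, so $\gamma'=1$ and $\gamma^2=1$. If $e=1$, then
$\lambda(-1)\in\ker\chi_s$ preserves $\Xi$. The section $t=-1$ then also bounds
a disc, which maps into $O$ by the maximum principle, and so $\gamma=1$. In
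either case $\gamma^e=1$.

Thus the $e$-fold cover of each annulus lifts to $\tilde O$. By Cauchy's
estimates, the lift of $|t|=1$ has length $O(\rho^H)$. The integral of $\theta$
over it is therefore $O(\rho^{2H})$. But this integral equals
$2\pi ie\mu_\lambda$, which has size $\rho^a$.
\end{proof}

We construct probes in two ways. For a subspace $\Pi\subset N_\Q$, let
$\mathcal R(\Pi)$ be the set of mirror reflections with coroot in $\Pi$, and put
$$\kappa_s(\Pi)=\sum_{\nu\in\Pi}|\pr{\chi_s}\nu| .$$
If $\dim\Pi<m$, a general point $b$ of $\Sigma=\{\mu|_\Pi=0\}\subset\tB$ is not
the vertex. By Lemma \ref{base}, $\mu$ is smooth at $b$. The walls and mirrors
through $b$ are exactly those whose vectors lie in $\Pi$.

\begin{lem}\label{flat}
Let $2\le\dim\Pi<m$ and $s\in\mathcal R(\Pi)$. Suppose that for all $\chi$,
$$p(\chi):=\frac12\sum_{\nu\in\Pi}|\pr\chi\nu|-\sum_{s'\in\mathcal R(\Pi)}\ell_{s'}(\chi)
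\ \ge\ H\ell_s(\chi).$$
Then $H\le1/2$.
\end{lem}
\begin{proof}
Assume $H>0$. Near $b$, rescale the $t^\chi$, allowing square roots of the
$\mu_\nu$, so that they have order $\pm\frac12\pr\chi\nu$ along $D^\pm_\nu$ and
order zero over all other divisors. Write $f\in R$ as $\sum F_\chi t^\chi$.
Then $F_\chi$ vanishes to order at least $\frac12|\pr\chi\nu|$ on each wall,
and has poles only on mirrors. Let $u$ be the order of vanishing along $\Sigma$.

Blow up $\Sigma$. At a general point where the exceptional divisor meets the
mirror of $s'$, take coordinates with $\mu_{\lambda_{s'}}=\rho\zeta$, where
$\rho$ defines the exceptional divisor and $s'$ changes the sign of $\zeta$
only. Adjoin $\sqrt\rho$. By our normalization, $s'(t^\chi)/t^{s'\chi}$ is a
unit. Hence there is an equivariant local section through the center of a given
ramified divisor, on which all the $t^\chi$ are units, even at $\rho=0$. On
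this section, (\ref{string}) bounds the order of pole along $\zeta=0$.

Let $q(\chi)=H\max_g\ell_s(g\chi)$, with $g$ in the group generated by
$\mathcal R(\Pi)$. This function is convex and invariant, and $q\le p$. Choose
a weight $\chi$ minimizing $u(F_\chi)-q(\chi)$, and among these take one of
greatest $W$-invariant Euclidean norm. Then $u(F_{\chi'})>u(F_\chi)$ for all
$\chi'\in\chi+\Z\chi_{s'}$ outside the segment $[\chi,s'\chi]$. In
(\ref{string}), take $P$ of degree $\ell_{s'}(\chi)$ vanishing at the other
lattice points of that segment, and keep the lowest power of $\rho$. We find
that the leading form of $F_\chi$ along $\Sigma$ has a pole of order at most
$\ell_{s'}(\chi)$ on the mirror of $s'$. Counting zeros and poles of this
homogeneous form gives $u(F_\chi)\ge p(\chi)\ge q(\chi)$.

By minimality, $u(F_{\chi'})\ge q(\chi')\ge H\ell_s(\chi')$ for every $\chi'$.
The section constructed for $s$ is thus a probe of order $1$ and length $H$,
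and Lemma \ref{neck} applies.
\end{proof}

\begin{cor}\label{flats}
Let $\dim\Pi<m$ and $s\in\mathcal R(\Pi)$. If $\mathcal R(\Pi)=\{s\}$, then
$\kappa_s(\Pi)\le6$. If the coroots in $\Pi$ span a plane, then $\kappa_s(\Pi)$
is bounded, except possibly when $\mathcal R(\Pi)$ consists of two commuting
reflections $s,s'$ with $\kappa_{s'}(\Pi)\le4$.
\end{cor}
\begin{proof}
Each $s'\in\mathcal R(\Pi)$ permutes the walls with vectors in $\Pi$, so
$$\frac12\sum_{\nu\in\Pi}|\pr\chi\nu|\ge\frac14\sum_{\nu\in\Pi}|\pr{\chi-s'\chi}\nu|
=\frac14\kappa_{s'}\ell_{s'}(\chi).$$
With one reflection, take $H=\kappa_s/4-1$. With two commuting reflections and
$\kappa_{s'}\ge5$, average the two inequalities with weights $\frac15$ and
$\frac45$, and take $H=\kappa_s/20-1$. Otherwise the reflections act
irreducibly on the plane, so $\kappa_s\le C\kappa_{s'}$ for every $s'$. We then
average all the inequalities with equal weights.
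\end{proof}

\begin{lem}\label{toric}
If $\dim\Pi<m$ and $\mathcal R(\Pi)$ is empty, then the wall vectors in $\Pi$
are linearly independent.
\end{lem}
\begin{proof}
Over a neighborhood of $b$, the variety $Y=\tX$ is \'etale over $X-0$ in
codimension one. So it has quotient singularities, and is $\Q$-factorial. All
the $D_\nu^\pm$, $\nu\in\Pi$, contain the closed orbit over $b$. Near this
orbit, a multiple of a given $D_\nu^+$ is the divisor of an eigenvector. Its
weight is non-zero on $\nu$ and zero on the other wall vectors in $\Pi$.
\end{proof}

The second construction of probes applies at a singular point of the base.

\begin{lem}\label{cox}
Let $V$ be a klt variety with an involution $s$ whose fixed locus is a normal
prime divisor $V_0=\dv\mu$, where $s\mu=-\mu$. Let $b\in V_0$, and let
$\Lambda$ be a finitely generated group of Weil divisor classes at $b$ on which
$s$ acts by $-1$. There are equivariant discs in $V_{reg}$ converging to $b$,
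with $\mu=\rho^a\zeta$, such that for each $H$ all but finitely many
$L\in\Lambda$ have the following property.

Lift $s$ to an involution of the $\C^*$-bundle $\Spec\bigoplus_j\cO(jL)$ over
$V_{reg}$, exchanging $j$ and $-j$, and let $\Xi$ be a component of its fixed
locus. Then the discs have equivariant lifts, centered on $\Xi$, on whose
boundaries $f_j=O(\rho^{H|j|})$ for every analytic germ
$f=\sum f_j\in\bigoplus\cO(jL)_b[1/\mu]$ with no pole along the blow-up of
$\Xi$.

The discs can be made to avoid a given closed set not containing $V_0$. The
number $a$ and the excluded classes can be chosen uniformly in algebraic
families.
\end{lem}
\begin{proof}
Represent $\Lambda$ by a free group of divisors not containing $V_0$. Its
section ring $\mathcal C$ is finitely generated over $\cO_b$, and
$\mathcal C_0=\mathcal C/\mu$ is a domain. Let
$\mathfrak a\subset\mathcal C_0$ be generated by the homogeneous non-units.
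Choose finitely many homogeneous non-units $g_l\in\mathcal C$, not divisible by
$\mu$, whose images generate $\mathfrak a$, and which generate $\mathcal C$
together with the homogeneous units. A {\em monomial of degree $d$} is a product
of $d$ of the $g_l$, a homogeneous unit, and a function analytic at $b$. Fix a
norm on $\Lambda\otimes\mathbb R$. Below, $c$ and $C$ are positive constants
independent of $L$ and $f$. A monomial of class $jL$ has degree at least
$c|j|\,\|L\|$.

Consider the finitely many Rees valuations $v$ of $\mathfrak a$, normalized by
$v(\mathfrak a)=1$. By Rees' theorem \cite{R}, an element of
$\mathfrak a^d-\mathfrak a^{d+1}$ has $v\le d+C$ for one of them. Fix
trivializations of the divisors $G+sG$, for $G$ in a basis of our group. Then
$g\cdot sg$ is a function for homogeneous $g$, and we put
$\hat v(g)=\frac12v(g\cdot sg)$. The difference $\hat v(g)-v(g)$ depends only on
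the class of $g$, and $c\le\hat v(g_l)\le C$. For $g$ of class $jL$, the number
$\hat v(g)$ is the valuation of the restriction of $g$ to $\Xi$.

Choose a rational vector field $\partial$, generically regular along $V_0$, with
$\partial\mu=1$ and $s\partial=-\partial$. It acts on sections, regarded as
rational functions. By the Leibniz rule, a monomial $P$ of degree $d$ satisfies
\begin{equation}\label{leib}
v(\partial^pP|_{V_0})\ge d-Cp,\qquad \hat v(\partial^pP|_{V_0})\ge cd-Cp .
\end{equation}
Take a general arc in $V_0$ through $b$, with parameter $\rho$, and flow along
$\partial$ for time $\rho^a\zeta$, with $a$ large. On the resulting discs, the
$g_l$ have no zeros for $\rho\neq0$. Lift the discs by the equation $t=s(t)$,
where $t$ is a product of units and of the $g_l$ having class $L$. On the lifts,
a monomial of degree $d$ and class $jL$ is $O(\rho^{cd})$.

Fix a large constant $q$, and choose $k$ so that $F=\mu^kf\in\mathcal C$. Then
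$F$ vanishes to order $k$ along $\Xi$. By successive division, write
$$F=\sum_{h<k}\mu^hP_h+\mu^kF' ,$$
where the image of $P_h$ in $\mathcal C_0$ has $\mathfrak a$-adic order
$d_h\leq\infty$, and $P_h$ is a sum of monomials of degree at least $d_h$. We
claim that $d_h\ge q(k-h)$ for all $h$, once $\|L\|$ is large. Granting this,
$f_j$ is a sum of terms $\mu^{-p}P$, with $P$ a monomial of degree
$d\ge\max(qp,\,c|j|\,\|L\|)$. For $q\ge2a/c$ such a term is $O(\rho^{cd/2})$,
and the estimate follows.

To prove the claim, choose $h$ minimizing $d_h+qh$. It suffices to treat this
$h$, and we may assume $d_h<\infty$. We have $d_{h-p}\ge d_h+qp$. The Laurent
polynomial
$$G=\sum_jG_j=\frac{1}{h!}\partial^hF\big|_{V_0}
=\sum_{p\le h}\frac1{p!}\partial^pP_{h-p}\big|_{V_0}$$
vanishes to order $k-h$ at $\Xi$. Choose a component of $P_h$, of class $jL$,
whose order is exactly $d_h$, and choose $v$ to be at most $d_h+C$ on it. By
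(\ref{leib}), the terms with $p>0$ have larger valuation. So
$v(G_j)\le d_h+C$. Since $jL$ is the class of a monomial of degree $d_h$, we get
$$\hat v(G_j)\le C(d_h+1).$$
On the other hand, (\ref{leib}) and $d_{h-p}\ge qp$ give
$\hat v(G_{j'})\ge\frac12c^2|j'|\,\|L\|$ for every $j'$. The terms of $G$ with
least $\hat v$ define a non-zero Laurent polynomial over the residue field,
still with a root of multiplicity $k-h$. One of them therefore has
$|j'|\ge(k-h)/2$. Hence
$$\tfrac14c^2(k-h)\|L\|\le C(d_h+1),$$
which proves the claim.

All choices were made in terms of $\mathcal C$, the normalized Rees algebra of
$\mathfrak a$, the field $\partial$, and an algebraic arc. In a family these
spread out from the generic fiber, and Noetherian induction gives uniformity.
\end{proof}

\begin{prop}\label{many}
For each mirror, $\kappa_s(N_\Q)\to\infty$.
\end{prop}
\begin{proof}
Otherwise, by Lemma \ref{class}, the anti-invariant classes $L=c(\chi_s)$ are
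unbounded. If $r=m$, then $\tB=\mathfrak t^*$ and $\Cl(\tB)=0$. So $r<m$, and
$\dim\tB\ge m+1\ge4$.

The non-$\Q$-factorial locus of $\tB$ has codimension at least three. Let
$\Sigma_1,\Sigma_2,\dots$ be its components of codimension three which lie in
the mirror. We claim that an anti-invariant class which is $\Q$-Cartier at their
generic points is torsion. A multiple of it comes from a divisor $G$ on
$P=\Proj\C[\tB]$ with $sG=-G$. Cut $P$ by general very ample hypersurfaces down
to a threefold. There $G$ is $\Q$-Cartier along the mirror, and is numerically
trivial on it, because $s$ fixes the mirror pointwise. The mirror is
proportional to the hyperplane class. Computing on a small
$\Q$-factorialization, we see that the restriction of $G$ to a general surface
section has degree zero and square zero. By the Hodge index theorem it is
numerically trivial, and so torsion, since this surface has $h^1(\cO)=0$.
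Restriction of Weil divisor classes to a general very ample divisor is injective
on normal projective varieties of dimension at least three \cite{RS}. This
proves the claim.

So $L$ is unbounded in the local class group at a general point $b\neq0$ of some
$\Sigma_l$. By Lemma \ref{base}, $\mu(\Sigma_l)$ is dense in the hyperplane
$\mu_\lambda=0$. Thus $b$ lies on no wall and no other mirror. By (\ref{fix}),
the stabilizer of the closed orbit over $b$ has Lie algebra contained in
$\C\lambda$. Hence there are eigenvectors $g_2,\dots,g_r$, invertible over $b$,
whose weights span $\lambda^\perp$. Replacing each $g_j$ by $g_j\cdot sg_j$
makes them $s$-invariant.

Apply Lemma \ref{cox} to the $\C^*$-bundle $Y/\ker\chi_s$ over $V=\tB$ near
$b$, and lift the discs to $Y$ by the equations $g_j=1$. Each
$\ker\chi_s$-component of an element of $R$ is regular along $D$, and has a
power which is an invariant times a Laurent monomial in the $g_j$. So we obtain
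probes of bounded order and unbounded length. This contradicts Lemma \ref{neck}.
\end{proof}

\begin{prop}\label{pair}
The numbers $\pr{\chi_s}\nu$, for mirrors $s$ and wall vectors $\nu$, are
bounded.
\end{prop}
\begin{proof}
Let $\Pi$ be the plane spanned by $\lambda_s$ and $\nu$. We bound
$\kappa_s=\kappa_s(\Pi)$. As $2<m$, Corollary \ref{flats} leaves only the case
$\mathcal R(\Pi)=\{s,s'\}$, with $ss'=s's$ and $\kappa_{s'}\le4$.

Write $\mu|_\Pi=\mu_1\chi_s+\mu_2\chi_{s'}$. No wall is a mirror. So, in the
coordinates $(\chi_s,\chi_{s'})$, the wall vectors in $\Pi$ come in pairs
$(d,\pm q)$ with $d,q>0$, and $\kappa_{s'}$ is $2$ or $4$. Work analytically
near a general point $b$ of $\mu_1=\mu_2=0$. Let $g$ and $t$ generate the parts
of $\C[Y]$ of weights $\chi_s$ and $\chi_{s'}$. The units $s'(g)/g$ and $s(t)/t$
equal $1$ on the respective mirrors, because ramified divisors are fixed
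pointwise. By averaging we arrange that $s'(g)=g$ and $s(t)=t$. Put $t'=s'(t)$.
After multiplying $t$ by an invariant unit,
$$tt'=\prod_{l=1}^{\kappa_{s'}/2}(m_l^2-\mu_2^2),$$
where the pair $(d,\pm q)$ contributes $m_l=(d/q)\mu_1$, repeated $q$ times.

On a ramified divisor over $\mu_2=0$ we have $t=t'=\pm\prod m_l$. If
$\kappa_{s'}=2$, both signs occur, by $s$-symmetry. In that case we replace $t$
by $t^2$ and put $m_2=m_1$. So in either case there are two factors, and we may
assume that $t=m_1m_2$ on a ramified divisor. The subgroup of $T$ fixing $g$ and
$t$ permutes the ramified divisors near the fiber over $b$. As in the last
proof, it therefore suffices to estimate functions which are invariant under
this subgroup and under $s'$. All others are integral over these and
$\lambda$-invariant units.

Such functions are Laurent polynomials in $g$ whose coefficients are functions
of $\mu_1$, the coordinates along $\mu_1=\mu_2=0$, and
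$$\eta=\mu_2^2,\qquad x=\frac{t-t'}{\mu_2},\qquad
y=\frac{t+t'-2m_1m_2}{\mu_2^2}.$$
These satisfy
$$x^2-4(m_1+m_2)^2=(y-2)\big(\eta(y+2)+4m_1m_2\big).$$
Call this hypersurface $V$. At $x=\mu_1=\eta=0$, $y=2$, it is the product of a
smooth germ and a three-dimensional ordinary double point. The involution $s$
fixes $\mu_1=0$ and exchanges the two rulings.

Every prime divisor of $V$ other than $\mu_1=0$ is the image of a divisor of
$\tX$ along which $\xi_\lambda$ is regular. Our functions therefore lie in
$\bigoplus\cO(jL)[1/\mu_1]$, where $L$ is the divisor of $g$. A pair $(d,\pm q)$
contributes to $L$, with multiplicity $d$, the image of $\{\mu_2=-m_l,\ t=0\}$.
This image is
$$\{\eta=m_l^2,\ x=m_ly+2m_{3-l}\}.$$
For $l=1,2$ these divisors are smooth and have the same tangent space at the
double point, so they belong to the same ruling. Hence $L$ is $\kappa_s/2$ times
a generator of the local class group.

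Now apply Lemma \ref{cox}, with discs avoiding $\eta=0$ and $\eta=m_l^2$. The
data vary algebraically with the ratio $m_1:m_2$. The discs lift to probes in
$Y$, of bounded order, whose length tends to infinity with $\kappa_s$. By Lemma
\ref{neck}, $\kappa_s$ is bounded.
\end{proof}

\section{The Finiteness Theorem}

\begin{prop}\label{alt}
After passing to a subsequence, one of the following holds.
\begin{description}
\item[(I)] $W$ is trivial, $T$ acts on $X$, and the quotients $X\git T=B$ are
bounded.
\item[(II)] $n\le4$, the lattice $N^W$ has rank $n$, and some wall vector has
non-zero $W$-invariant part.
\end{description}
\end{prop}
\begin{proof}
If there is no mirror, then $W$ is trivial and (I) follows from Proposition
\ref{bdd}. Suppose that $s$ is the reflection in a mirror. The space $N_\Q$ is
the direct sum of $N^W_\Q$ and the span of the coroots. By Proposition
\ref{pair}, the projections of the wall vectors to the second summand lie in a
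fixed finite set. By Proposition \ref{many}, there are therefore unboundedly
many wall vectors
$$\nu_j=\varpi+q_j,\qquad q_j\in N^W_\Q,$$
with the same projection $\varpi$, where $\pr{\chi_s}\varpi\ne0$. Let $Q$ be the
span of the $q_j$.

Consider $\Pi=\Q\lambda_s+\Q\varpi+Q$. Its coroots lie in
$\Q\lambda_s+\Q\varpi$, and $\kappa_s(\Pi)$ is unbounded. If $\mathcal R(\Pi)$
consists of commuting reflections $s,s'$, then $\pr{\chi_{s'}}\varpi\ne0$, so
$\kappa_{s'}(\Pi)$ is also unbounded. Corollary \ref{flats} therefore forces
$\dim\Pi=m$.

If $\varpi\notin\Q\lambda_s$, then $\Q\varpi+Q$ has dimension $m-1$. It contains
all the $\nu_j$, and any coroot in it is proportional to $\varpi$. This
contradicts Corollary \ref{flats} or Lemma \ref{toric}. Hence
$\varpi\in\Q\lambda_s$, and $Q=N^W_\Q$ has dimension $m-1=n$.

Finally, suppose that $n\ge5$, and choose $q_1,\dots,q_4$ linearly independent.
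The span of $\lambda_s,\nu_1,\dots,\nu_4$ has dimension $5<m$ and contains no
other coroot. It contains the eight wall vectors $\nu_j,s\nu_j$, so
$\kappa_s\ge8$. This contradicts Corollary \ref{flats}.
\end{proof}

For $\nu\in N^W$ the function $\mu_\nu$ lies in $R_2$. So $N^W$ generates a
Hamiltonian torus action on $X$, which is conjugate to the complexification of a
torus of isometries. The symmetry rank is thus at least $r\geq1$ in case (I),
and at least $n$ in case (II).

\begin{proof}[Proof of Theorem \ref{A}]
(a) In case (I), $X\red T$ is the fiber $\mu^{-1}(0)\subset B$. It is normal by
Lemma \ref{base}, and its ring is generated in bounded degree. To see that it is
a symplectic variety, take the GIT quotient of $X$ with respect to a generic
character. This is projective and birational over $B$, so it has connected
fibers. Its part over $\mu=0$ is a symplectic orbifold of dimension $2m-2r$,
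being the reduction of a locally free action on an open subset of $X-0$. It is
connected, and maps birationally onto $X\red T$. Hence the symplectic form
extends to resolutions of $X\red T$.

Assign to each $M$ the least $d$ such that some reduction $X\red T$ is a
symplectic variety generated in degrees at most $d$. (We allow the trivial
torus, and count a point as a symplectic variety.) Case (II) does not occur for
the orbifolds in question. So every sequence of them has a subsequence on which
$d$ is bounded, and thus $d$ is bounded. Namikawa's theorem \cite{N} now gives
the finite set.

(b) We have seen that every infinite sequence contains orbifolds of positive
symmetry rank. This proves the assertion about finite isometry groups.

Suppose next that $b_2(M_i)=0$ for all $i$, so that $R$ is factorial. Let $\nu$
be a wall vector. The image of $D_\nu^+$ in $X$ is defined by a prime $h\in R$
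dividing the norm of $\mu_\nu$. By (\ref{low}), $h\in S$, so $h$ also vanishes
on $D_\nu^-$. The two divisors are therefore conjugate under $W$. Hence
$g\nu=-\nu$ for some $g\in W$, and $\nu$ has no invariant part. This excludes
case (II), and shows that there are no walls in case (I).

Now $X\to B$ is a principal bundle in codimension one. The inverse image of any
divisor is principal, with an eigenvector as equation, so $c:N^*\to\Cl(B)$ is
onto. Since $\Cl(B)$ is a fixed group and $r\geq1$, there are characters
$\chi\ne0$ with $c(\chi)$ bounded. This contradicts Lemma \ref{class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take a sequence of counterexamples with $b_2\to\infty$. In case (II) the
conclusion holds, so we are in case (I). The group $\Cl(X)$ is generated by
$\Cl(B)$ and the $D_\nu^+$. If $r<m$, there are at most $r$ walls by Lemma
\ref{toric}, and $b_2$ is bounded. So $r=m$ and $B=\mathfrak t^*$.

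Let $\nu_1,\dots,\nu_k$ be the wall vectors. They span $N_\Q$, since $R$ has no
non-constant units. Let $G$ be the kernel of the homomorphism $(\C^*)^k\to T$
which they define. Normalize the $t^\chi$ globally as in Lemma \ref{flat}. Then
$R$ is free over $\C[\mathfrak t^*]$ on the elements
$$g_\chi=t^\chi\prod_j\mu_{\nu_j}^{|\pr\chi{\nu_j}|/2}.$$
The substitutions
$$\mu_{\nu_j}=x_jy_j,\qquad
g_\chi=\prod_jx_j^{\max(\pr\chi{\nu_j},0)}\,y_j^{\max(-\pr\chi{\nu_j},0)}$$
identify $X$ with $\C^{2k}\red G$. The real structure of $X$ preserves degrees
and reverses weights, so $\deg g_\chi=\deg g_{-\chi}=\sum_j|\pr\chi{\nu_j}|$.
The identification is therefore graded.

At a non-zero point of the zero level of the hyper-K\"ahler moment map, the
vanishing quaternionic coordinates correspond to vectors $\nu_j$ in a proper
subspace. These are independent by Lemma \ref{toric}, so the compact form of $G$
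acts locally freely there. Its Galicki--Lawson quotient of $\HP_{k-1}$ is thus a
positive quaternionic-K\"ahler orbifold with cone $X$. By Proposition \ref{fin},
it is homothetic to $M$, a contradiction.
\end{proof}

\section{Other Results}

None of the hypotheses in Theorem \ref{A}(b) can be dropped from the assertion
about $b_2$. The quotients of $\HP_n$ by products of $n+1$ binary dihedral
groups are infinite in number, and have $b_2=0$ and finite isometry group.
Circle reductions of $\HP_{n+1}$ give infinitely many simply connected examples
with $b_2=1$ \cite{GL,BG}. For $n=1$, Hitchin's self-dual Einstein metrics on
$S^4$, with cone angle $2\pi/k$ along a Veronese surface \cite{H}, have $b_2=0$
and are simply connected orbifolds for every odd $k$.

The finite classes in Theorem \ref{A}(b) contain more than symmetric spaces.
Reduce $\HP_{n+3}$ by $Sp(1)$, acting irreducibly on $\C^{2n+8}$. The action is
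locally free away from the origin, so the quotient is an orbifold. The zero set
of the complex moment map is a complete intersection whose singular locus has
dimension $2$. It is therefore factorial, with simply connected smooth locus,
and its unstable points have codimension at least $n$. So the quotient is simply
connected, with $b_2=0$. The representation has no quadratic invariant, so
$R_2=0$ and the isometry group is finite.

Our method gives no explicit value for $c_n$, and does not enumerate the finite
sets of Theorem \ref{A}. Nor do we prove that case (II) of Proposition \ref{alt}
occurs, so we make no claim that the restriction $n\ge5$ is optimal.

\end{document}
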